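\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}{Algorithm}
\renewcommand{\thealgorithm}{\Alph{algorithm}}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gr}{gr}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bP}{\boldsymbol{P}}

\begin{document}
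\title[Functorial destackification of wild stacks]{Functorial destackification of wild stacks\\ with Sylow subgroups of order $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a functorial destackification for a class of Deligne--Mumford stacks which need not be tame. The dimension is arbitrary, and the stabilisers need not act linearly. We assume that the base field is perfect, that its characteristic $p$ exceeds an explicit constant depending only on the dimension, and that $p^2$ does not divide the order of any stabiliser modulo the generic one. The output is a smooth stack, obtained from its smooth coarse space by a root stack, an Artin--Schreier stack and a gerbe. Under the same assumptions, we deduce a simultaneous resolution theorem for Galois covers and the existence of clean models, in the sense of Kato, for characters of order $p$.
\end{abstract}

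\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main theorem}
Let $X$ be an algebraic stack with finite inertia over a field of characteristic $p>0$, and let $X_\cs$ be its coarse space. To \emph{destackify} $X$ is to find a proper birational morphism $X'\to X$ such that $X'$ and $X'_\cs$ are both smooth and the map between them has a simple shape. For smooth tame stacks this is always possible. It was proved by Bergh \cite[Theorem~1.2]{B} when the stabilisers are diagonalisable, and by Bergh and Rydh \cite{BR} in general; see \cite{Kr,ATW20} for variants. These results start from the fact that a tame stabiliser acts linearly in suitable local coordinates.

For $\ZZ/p$ that fact is false, and the results in the wild case have been confined to low dimension or to special actions. On surfaces there are Piltant's work on Jung's method \cite{Pi} and Kato's theorem on clean models \cite{Ka}. Linear actions of $\ZZ/p$ are treated by Fan and Li \cite{FL}. For infinitesimal analogues, see \cite{Po} in dimension at most three and \cite{PRY} in the linear case.

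Here we treat arbitrary actions of $\ZZ/p$, and of all groups of order not divisible by $p^2$, in any dimension, provided that $p$ is large. We produce a diagram
$$
X\longleftarrow X'\longrightarrow X'_\rig\longrightarrow T\longrightarrow X'_\cs .
$$
The new feature is the map $X'_\rig\to T$. It is an \emph{Artin--Schreier stack} (Definition~\ref{def-as}), locally the stack quotient of a smooth hypersurface $z^p-t^{p-1}z=f$ by $z\mapsto z+t$.

\begin{theorem}[Functorial wild destackification]\label{thm-main}
Let $d\ge1$, and let $k$ be a perfect field of characteristic $p>2^{2^{2d+9}}$. Let $X$ be a normal Deligne--Mumford stack of finite type over $k$, of dimension at most $d$ and with finite inertia. Assume that at each geometric point the index of the generic stabiliser in the stabiliser is not divisible by $p^2$. Let $\Sigma\subset X$ be closed and nowhere dense, and let $U$ be the largest open substack of $X\setminus\Sigma$ which is a smooth gerbe.

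Then there is a proper birational morphism $X'\to X$, with diagonalisable relative stabilisers, which is an isomorphism over $U$ and has the following properties.
\begin{enumerate}
\item The stack $X'$ is smooth, and $X'\setminus U$ is a simple normal crossings divisor.
\item The space $X'_\cs$ is smooth, and $X'_\cs\setminus U_\cs$ is a simple normal crossings divisor.
\item The coarse map is the composition of a gerbe $X'\to X'_\rig$, an Artin--Schreier stack $X'_\rig\to T$ and a root stack $T\to X'_\cs$ along this divisor.
\end{enumerate}
Among pairs $(X,\Sigma)$ as above, the construction is functorial with respect to \'etale gerbes, algebraic extensions of $k$, and base change along smooth morphisms to $X_\cs$. In particular, it is functorial for \'etale stabiliser preserving morphisms.
\end{theorem}

The best possible statement would be Bergh's theorem with tameness simply omitted. This is false for every $p$: a wild factor is needed in (3), and the base cannot even be an arbitrary field (Example~\ref{ex-sharp}). What one can hope for is Theorem~\ref{thm-main} for all $p$ and all finite stabilisers, and we do not prove that. Nor do we show that $X'\to X$ is a sequence of smooth stacky blow-ups when $X$ is smooth, since our intermediate stacks may be singular. For smooth tame stacks, \cite{BR} therefore remains the stronger result.

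The proof first removes the Sylow $p$-subgroups and resolves the tame stack that is left. The wild part is then a hypersurface $z^p-t^{p-1}z=f$, which has to be made smooth by modifying its base alone. We use weighted blow-ups, as in \cite{ATW24,Mc,W}. The lexicographic invariant of those papers behaves badly in characteristic $p$ (see \cite[\S2.2]{AT}), so we minimise a convex function of the weights instead, in the spirit of Kempf \cite{Ke}. For large $p$ the minimising centre is unique and rigid. The key point is that rigidity forces the centre to descend to the base of the hypersurface (Lemma~\ref{lem-align}). Bergh's algorithm then removes the tame stackiness.

Along the way we prove resolution and principalisation in large characteristic, in the functorial form that we need. We claim no priority for resolution itself. Perry and Schreieder \cite{PS} sketch a proof for varieties in large characteristic, and mention an anonymous formalised proof in all characteristics. Neither is used here.

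\subsection*{Applications}
Let $k$, $d$ and $p$ be as in Theorem~\ref{thm-main}. The first application is a form of Jung's theorem for wild covers.

\begin{corollary}[Simultaneous resolution]
Let $G$ be a finite group with $p^2\nmid|G|$, acting faithfully on a normal variety $W$ of dimension at most $d$. There is an equivariant proper birational morphism $W'\to W$ of algebraic spaces such that $W'$ has only simplicial toric singularities and $W'/G$ is smooth.
\end{corollary}

Indeed, take $X=[W/G]$. The stack $W\times_XX'$ is smooth with diagonalisable stabilisers, and its coarse space $W'$ satisfies $W'/G=X'_\cs$.

The second application extends Kato's theorem on surfaces to all dimensions, for characters of order $p$. It is proved at the end of the paper.

\begin{corollary}[Clean models]\label{cor-clean}
Let $U$ be a smooth dense open subset of a normal variety $Y_0$ of dimension at most $d$, and let $\chi\in\mathrm H^1(U,\ZZ/p)$. There is a smooth algebraic space $Y$ and a proper birational morphism $Y\to Y_0$, which is an isomorphism over $U$, such that $Y\setminus U$ has simple normal crossings and $\chi$ is clean on $Y$.
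\end{corollary}

\subsection*{Outline of the paper}
Section~\ref{sec-prel} fixes terminology and recalls what we use from \cite{B}. Section~\ref{sec-discs} proves an estimate for monomial valuations, which is the source of the bound on $p$. Section~\ref{sec-centre} constructs the optimal centre, and Section~\ref{sec-res} applies it to tame stacks. Section~\ref{sec-destack} treats the wild part and proves Theorem~\ref{thm-main}.

\section{Weighted blow-ups and Artin--Schreier stacks}\label{sec-prel}
\subsection{Basic terminology}
We use the terms \emph{orbifold}, \emph{standard pair} and \emph{stabiliser preserving} as in \cite{B}. Empty blow-ups and empty components of divisors are discarded. Our constructions involve no choices, so they descend from $\bar k$ to $k$. We therefore assume that $k$ is algebraically closed. We put $n=d+2$.

A \emph{chart} of a stack $T$ is an affine scheme $V$ of finite type with an action of a smooth diagonalisable group $\Gamma$, together with an \'etale stabiliser preserving morphism $[V/\Gamma]\to T$. All our tame stacks will have dimension at most $d$ and will be covered by charts. The dimension of $V$ is not bounded, but the generic points of the fibres of $V\to T$ have codimension at most $d$. Hence an invariant open subset containing all points of codimension at most $d$ is equal to $V$.

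\subsection{Weighted blow-ups}
Let $R$ be a regular local ring. A regular system of parameters $x_i$ and real \emph{weights} $w_i\ge0$ define a valuation $v$: the ideal $F_a=\{v\ge a\}$ is generated by the monomials $x^\alpha$ with $\alpha\cdot w\ge a$. We call $v$, or $F$, a \emph{centre}. Any regular system of parameters $x'_i$ with $v(x'_i)\ge w_i$ defines the same centre. We say that $v'$ \emph{dominates} $v$ if $v'\ge v$. Thus two centres with the same weights are equal if one dominates the other.

A centre on a smooth scheme $V$ is a filtration which is locally of this form, with rational weights. Its \emph{support} is cut out by the parameters of positive weight. Near each connected component of the support, let $N$ be the least positive multiple of $2p$ such that all $Nw_i$ are even integers. Following \cite{W}, put
$$
B=\Spec\OO_V[s,\;F_{l/N}\,s^{-l}: l>0],
$$
and let $B^+\subset B$ be the complement of the common zero locus of the $F_{l/N}s^{-l}$. The scheme $B$ is smooth, with coordinates $s$ and $x_i^\dagger=x_i/s^{Nw_i}$ of degrees $-1$ and $Nw_i$. The \emph{weighted blow-up} is the proper birational morphism $[B^+/\Gm]\to V$, with exceptional divisor $s=0$. The construction descends to stacks. Charts of the blow-up are invariant affine open subsets of $B^+$, with group $\Gamma\times\Gm$. Root stacks have charts of the same kind.

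Using even weights makes normal crossings automatic.

\begin{lemma}\label{lem-snc}
Let $T_r\to\dots\to T_0$ be a sequence of weighted blow-ups of smooth stacks, and let $E^1,\dots,E^r\subset T_r$ be the strict transforms of the exceptional divisors. They have simple normal crossings. On a chart with group $\Gamma\times\Gm^r$, the divisor $E^j$ is the fixed locus of the element $\iota_j=-1$ of the $j$-th factor $\Gm$.
\end{lemma}
\begin{proof}
We use induction on $r$. The last centre is invariant under the commuting involutions $\iota_j$ with $j<r$. At a closed point, we may therefore choose its parameters to be eigenvectors for those $\iota_j$ which fix the point. Such an $\iota_j$ negates exactly one parameter $x_{i(j)}$, which is an equation for the $j$-th divisor. On $B^+$ it negates only the coordinate $x^\dagger_{i(j)}$, and $\iota_r$ negates only $s$.
\end{proof}

\subsection{Artin--Schreier stacks}
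\begin{definition}\label{def-as}
Let $(T,E)$ be a standard pair. A morphism $Y\to T$ is an \emph{Artin--Schreier stack} if $T$ is covered by smooth morphisms $V\to T$ over which $Y$ becomes $[W/(\ZZ/p)]$, where
$$
W=\{z^p-t^{p-1}z=f\}\subset V\times\Aff^1,\qquad \sigma z=z+t .
$$
Here $t,f\in\OO_V$, the function $t$ is invertible outside $E$, and $df$ is non-zero in the fibre of $\Omega^1_V(\log E)$ at every zero of $t$.
\end{definition}

The scheme $W$ is \'etale over $V$ where $t\neq0$. Where $t=0$, the function $f$ and the equations of $E$ belong to a system of coordinates on $V$, and replacing $f$ by $z$ gives coordinates on $W$. Thus $Y$ is smooth, $E$ pulls back to a simple normal crossings divisor, and $Y_\cs=T_\cs$.

\begin{example}\label{ex-sharp}
In this example $k$ is any field of characteristic $p$. Let $t=x^p-a$ with $a\in k$, let $W$ be the smooth curve $z^p-t^{p-1}z=x$, and let $X=[W/(\ZZ/p)]$. If $X'\to X$ is proper and birational and $X'$ is smooth, then $X'_\cs=\Aff^1$. The stack $X'$ cannot be tame over $t=0$. Otherwise the torsor $W\times_XX'$ would descend to $\Aff^1$, whereas $W\to\Aff^1$ is ramified. So $X'$ is never a root stack. Moreover, if $a\notin k^p$, the image of the stacky locus of $X'$ lies in no divisor which is smooth over $k$.
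\end{example}

\subsection{Tame destackification}
\begin{theorem}[Bergh]\label{thm-bergh}
Let $(T,E)$ be a standard pair, where $T$ is an orbifold with diagonalisable stabilisers. There is a sequence of smooth blow-ups and root stacks along components of the divisor, after which the coarse pair is a standard pair and the stack is a root stack over it. The sequence is functorial for smooth stabiliser preserving morphisms. Near a closed point $o$ of a chart, the centre of each blow-up is the intersection of some components of the divisor with the fixed scheme of a subgroup scheme of the stabiliser of $o$.
\end{theorem}

This is \cite[Theorem~1.2]{B}, apart from the last sentence, which is read off from the algorithms in \cite[\S8]{B}. Each centre there is locally an intersection of components or the maximal locus of a smooth conormal invariant. Such a locus is computed to have the stated form in the proof of the last proposition of \cite[\S6]{B}.

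\section{Discs}\label{sec-discs}
In this section $R$ is a complete regular local $k$-algebra whose residue field $\kappa$ is finitely generated over $k$. Choose a regular system of parameters $x$ and lifts $u$ of a $p$-basis of $\kappa$. Then $R=\kappa[[x]]$ with $u\subset\kappa$, and $(u,x)$ is a $p$-basis of $R$. We write $\partial^{(\alpha)}$ for Hasse derivatives with respect to a $p$-basis, and $\ord$ for the $\mm$-adic order.

\begin{definition}
A \emph{disc} over $R$ consists of a $k$-algebra map $R\to S=K[[\xi_1,\dots,\xi_r]]$ taking $p$-bases to $p$-bases, with $K$ algebraically closed, and a centre $v$ on $S$ with parameters $\xi_i$ and weights $w_1\ge w_2\ge\cdots$. Put $|w|=\sum w_i$. The \emph{defect} of the disc is
$$
\delta=|w|-\max_x\textstyle\sum_iv(x_i),
$$
where $x$ runs through the regular systems of parameters of $R$.
\end{definition}

The map $R\to S$ need not be local. It commutes with Hasse derivatives, so it is injective. The $dx_i$ are linearly independent at the closed point of $S$. Hence $v(x_i)\le w_i$ once the $x_i$ are sorted by decreasing value, and $\delta\ge0$. The maximum exists because $v$ takes finitely many values below any bound. By Taylor expansion, a centre on $R$ gives a disc of defect zero with the same non-zero weights.

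Our aim is to dominate a disc of positive defect by a centre with smaller weights, in a suitable sense. In the next three lemmas we fix a disc.

\begin{lemma}\label{lem-der}
Let $x$ attain the maximum in the definition of $\delta$.
\begin{enumerate}
\item If $\delta=0$, then $v|_R$ is a centre with weights $w$.
\item If $v\le b\cdot\ord$ on $R$, then $v|_R$ is dominated by the centre with parameters $x_i$ and weights $\min(b,v(x_i)+2\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $y=(u,x)$. We first show that
\begin{equation}\label{eq-der}
v(\partial_y^{(\alpha)}f)\ge v(f)-\textstyle\sum_i\alpha_i\,(v(y_i)+2\delta).
\end{equation}
Let $c_i$ be variables of weight $v(y_i)+2\delta$, and let $e_j\in(c)S[[c]]$ solve $y(\xi+e)=y+c$. With $J=(\partial y_i/\partial\xi_j)$, this means
$$
e=J^{-1}\Bigl(c-\sum_{|\beta|\ge2}\partial_\xi^{(\beta)}(y)\,e^\beta\Bigr).
$$
Since $\det J$ is a unit and $v(J_{ij})\ge v(y_i)-w_j$, Cramer's rule gives $v((J^{-1})_{ji})\ge w_j-v(y_i)-\delta$. By induction on the degree in $c$, all terms of $e_j$ have weight at least $w_j+\delta$. So all terms of $f(\xi+e)=\sum\partial_y^{(\alpha)}(f)c^\alpha$ have weight at least $v(f)$, which is \eqref{eq-der}.

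Let $x^\alpha$ occur in $f\in\kappa[[x]]$. Then $\partial_x^{(\alpha)}f$ is a unit. If $\delta=0$, we get $v(f)\le v(x^\alpha)$, and (1) follows. For (2), write $\alpha=\alpha'+\alpha''$, where $\alpha''$ is the part on the indices with $v(x_i)+2\delta<b$. Then $\partial_x^{(\alpha'')}f$ has order at most $|\alpha'|$, and hence value at most $b|\alpha'|$. Now apply \eqref{eq-der}.
\end{proof}

For a valuation $v$, an element $h$ with $v(h)\ge0$ and a number $a\ge0$, put
$$
v_{h,a}\Bigl(\sum f_j\,(z-h)^j\Bigr)=\min_j\,(v(f_j)+ja).
$$
This valuation depends only on the ball $\{\rho: v(\rho-h)\ge a\}$. On polynomials with coefficients of non-negative value, it satisfies
\begin{equation}\label{eq-conc}
v_{h,a}\ge v_{h,b}\ge (b/a)\,v_{h,a}\qquad(0\le b\le a).
\end{equation}

The next lemma lowers degrees by taking Frobenius roots, as in the theory of test ideals \cite{BMS}.

\begin{lemma}\label{lem-cartier}
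Let $h\in\Frac S$ with $v(h)\ge0$, and let $0\le\tau\le a$. Assume that some monic $P\in R[z]$ of degree $e\ge1$ has $v_{h,a}(P)\ge e(a-\tau)$. Then for each $M\ge1$ there is a monic $Q\in R[z]$ of degree $M$ with
$$
v_{h,a}(Q)\ge Ma-(M+1)\tau-\delta .
$$
\end{lemma}
\begin{proof}
Let $y$ be as in the previous proof and let $q=p^i$. Define $\Phi$ on $(\Frac S)[z]$ by $\mathcal C^i(f\,dy\wedge dz)=\Phi(f)\,dy\wedge dz$, where $\mathcal C$ is the Cartier operator on top forms. The forms $dy\wedge dz$ and $d\xi\wedge d(z-h)$ differ by a unit of $S$. Computing $\mathcal C$ in the coordinates $(\xi,z-h)$ gives
$$
q\,v_{h,a}(\Phi f)\ge v_{h,a}(f)-(q-1)(|w|+a).
$$
Write $qM+q-1=le+l'$ with $0\le l'<e$, and put $Q=\Phi\bigl((\prod y_j)^{q-1}z^{l'}P^l\bigr)$. Computing in the coordinates $(y,z)$ shows that $Q$ lies in $R[z]$ and is monic of degree $M$. The inequality gives
$$
v_{h,a}(Q)\ge Ma-(M+1)\tau-\delta-ea/q .
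$$
On polynomials of degree $M$ over $R$, the valuation $v_{h,a}$ takes finitely many values below any bound. So it suffices to take $q$ large.
\end{proof}

\begin{lemma}\label{lem-transfer}
In the situation of Lemma~\ref{lem-cartier}, assume that $h\in S$, $a>0$ and $w_1\le a$. Let $M<p$ be a positive multiple of $4$, put
$$
\ell=(M+1)\tau+\delta,\qquad \varepsilon=36\ell/(Ma),
$$
and assume $\varepsilon\le1/2$. Let $v'$ be a centre on $R$ dominating $v$, with parameters $x_i'$ and weights $w_i'$. Then there is $h'\in R$ such that $v_{h,a}$ is dominated on $R[z]$ by the monomial valuation which gives $z-h'$ the weight $a$ and $x'_i$ the weight $\min(a,w_i'/(1-\varepsilon))$.
\end{lemma}
\begin{proof}
Let $\rho_1,\dots,\rho_M$ be the roots of the polynomial $Q$ of Lemma~\ref{lem-cartier}. Extend $v$ and $v'$ to fields containing them. Put $j=M/4$ and $\theta=\ell/(ja)=\varepsilon/9$.

\emph{Step 1: comparison at most roots.} The numbers $\ell_i=\max(0,a-v(\rho_i-h))$ have sum at most $\ell$. For $0\ne f\in R[z]$, \eqref{eq-conc} gives $v_{\rho_i,a}(f)\ge(1-\ell_i/a)v_{h,a}(f)$. Let $c$ be a variable of weight $a$. The polynomial $\prod_i(Y-f(\rho_i+c))$ has coefficients in $R[c]$, so its Newton polygon for $v'$ lies on or above the one for $v$. Hence the $j$ smallest of the numbers $v'_{\rho_i,a}(f)$ have sum at least $(j-\ell/a)v_{h,a}(f)$. It follows that
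\begin{equation}\label{eq-most}
v'_{\rho_i,a}(f)\ge(1-\theta)\,v_{h,a}(f)\qquad\text{for more than $3j$ indices $i$.}
\end{equation}

\emph{Step 2: a rational cluster.} Taking $f=Q$, we find a root $\rho$ with $v'_{\rho,a}(Q)\ge Ma-5\ell$. In other words, $\sum_i\max(0,a-v'(\rho_i-\rho))\le5\ell$. Put $b=(1-5\theta)a$. The ball $\{v'(z-\rho)\ge b\}$ then contains at least $3j$ roots, and $v'_{\rho,b}(Q)\ge Mb-5\ell$.

As $M<p$, the roots are separable over $\Frac R$. The ball contains more than half of them, so it is stable under the decomposition group of $v'$. The mean of the roots in the ball is defined, again since $M<p$. It lies both in the ball and in the decomposition field. Since $\Frac R$ is dense in that field, the ball contains an element of $\Frac R$.

We may therefore apply Lemma~\ref{lem-cartier} to $v'_{\rho,b}$ and $Q$, with defect $0$ and $\tau=5\ell/M$, to obtain a polynomial $z-h'$ of degree one. It satisfies
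$$
v'(h'-\rho)\ge b-10\ell/M\ge(1-8\theta)a .
$$
For each $f$, one of the roots in the ball satisfies \eqref{eq-most}. By \eqref{eq-conc} we get
\begin{equation}\label{eq-eval}
v'(f(h'))\ge(1-8\theta)(1-\theta)\,v_{h,a}(f)\ge(1-\varepsilon)\,v_{h,a}(f).
\end{equation}

\emph{Step 3: the weights.} Let $x'^\alpha(z-h')^l$ occur in $f$. Write $\alpha=\alpha'+\alpha''$, where $\alpha''$ is the part on the indices with $w_i'/(1-\varepsilon)>a$. Let $f_1$ be the Hasse derivative of $f$ of multi-order $(\alpha'',l)$ in the coordinates $(x',z-h')$. Then $x'^{\alpha'}$ occurs in $f_1(h')$. All weights of $v_{h,a}$ are at most $a$, so a differential operator of order $i$ lowers $v_{h,a}$ by at most $ia$. Applying \eqref{eq-eval} to $f_1$ gives
$$
v_{h,a}(f)\le \alpha'\cdot w'/(1-\varepsilon)+(|\alpha''|+l)a,
$$
as required.
\end{proof}

Put $\lambda_i=2^{4^{i+2}}$ for $i\ge0$. Then
$$
\lambda_{i+1}=\lambda_i^4,\qquad \lambda_1+\dots+\lambda_i<2\lambda_i,\qquad\lambda_i\ge1440\cdot6^i,
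$$
and our assumption on the characteristic reads $p>\lambda_n^2$. For a weight vector with at most $m$ non-zero entries, sorted decreasingly, put
$$
\mu_m(w)=\lambda_mw_1+\lambda_{m-1}w_2+\dots+\lambda_1w_m .
$$
As a function of the unsorted weights, $\mu_m$ is a maximum of linear forms, hence convex.

\begin{prop}\label{prop-hull}
Let $\dim R\le m\le n$, and consider a disc with at most $m$ non-zero weights. Then $v|_R$ is dominated by a centre whose weights $w'$ satisfy $w'_1\le w_1$ and
$$
\mu_m(w')\le\mu_m(w)-6^{-m}\delta .
$$
\end{prop}
\begin{proof}
We use induction on $m$. By Lemma~\ref{lem-der}(1) we may assume $\delta>0$, so $m\ge1$. Put $M=\lambda_{m-1}^2$ and $\tau=\delta/M$. As $\delta\le mw_1$, we have $\tau<w_1$.

If $v\le(w_1-\tau)\ord$ on $R$, then Lemma~\ref{lem-der}(2) gives a centre with $w_1'\le w_1-\tau$ and $w_i'\le w_i+2\delta$. It satisfies
$$
\mu_m(w')\le\mu_m(w)-\lambda_m\tau+4\lambda_{m-1}\delta\le\mu_m(w)-\delta .
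$$

Otherwise there is $0\neq f\in\mm$ with $v(f)>(w_1-\tau)\ord f$. Take a $p$-basis $(u,y,z)$, where $(y,z)$ is a regular system of parameters, and add general $k$-multiples of $z$ to the $u_i$ and $y_i$. Then $\partial\xi_1/\partial z$ is a unit. Moreover, $f$ is a unit times a Weierstrass polynomial $P$ in $z$ of degree $\ord f$ over $R_0=\kappa[[y]]$, where $\kappa$ is now the coefficient field containing the new $u$.

Let $S_0\subset S$ be the power series ring annihilated by all $\partial_z^{(i)}$ with $i>0$. It contains $R_0$. We have $\xi_1=\text{unit}\cdot(z-h)$ with $h\in S_0$. Since $w_1$ is the largest weight, the other $\xi_i$ may be replaced by their values at $z=h$. This gives a disc $R_0\to S_0$ with weights $(w_2,w_3,\dots)$, and $v=v_{h,w_1}$ on $S_0[z]$. Let $\delta_0$ be its defect.

Lemma~\ref{lem-cartier} gives $h_0\in R_0$ with $v(z-h_0)\ge w_1-2\tau-\delta_0$. If $h_0$ is a unit, the left side is $0$ and we may replace $h_0$ by $0$. Thus $\delta\le2\delta_0+2\tau$, and so $\delta\le3\delta_0$.

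By induction, the disc over $R_0$ is dominated by a centre with weights $w''$ such that $w_1''\le w_1$ and $\mu_{m-1}(w'')\le\mu_{m-1}(w_2,\dots)-6^{1-m}\delta_0$. Apply Lemma~\ref{lem-transfer} to it, with $a=w_1$. We have $\ell\le5\delta_0$, so $\varepsilon\le180\,\delta_0/(Mw_1)\le1/2$.

The resulting valuation is positive on $P$. Hence $h'$ is not a unit, and the valuation is a centre on $R$. It dominates $v$ on $R_0[z]$, and therefore on $R$, by Weierstrass division by high powers of $P$. Its weights satisfy $w'_1=w_1$ and
\begin{align*}
\mu_m(w')&\le\lambda_mw_1+(1+2\varepsilon)\mu_{m-1}(w'')
\le\mu_m(w)-6^{1-m}\delta_0+4\varepsilon\lambda_{m-1}w_1\\
&\le\mu_m(w)-(6^{1-m}-720/\lambda_{m-1})\,\delta_0\le\mu_m(w)-6^{-m}\delta .\qedhere
\end{align*}
\end{proof}

\section{The optimal centre}\label{sec-centre}
\begin{definition}
A \emph{datum} $\bP$ over a ring is a finite family of non-constant monic polynomials. A disc, or a centre, is \emph{admissible} for $\bP$ if it has at most $n$ non-zero weights, all at most $1$, and if for each $P\in\bP$ there is a \emph{shift} $h$ in $S$, respectively in $R$, such that
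$$
P(z+h)=z^e+a_1z^{e-1}+\dots+a_e\qquad\text{with }v(a_j)\ge j .
$$
Its \emph{invariant} is $\inv(w)=(\mu_n(w),\sum w_i^2)$, ordered lexicographically. An admissible centre is \emph{optimal} if no admissible disc has smaller invariant.
\end{definition}

The condition on $h$ says that $v(\rho-h)\ge1$ for all roots $\rho$ of $P$. So $h$ is unique modulo $F_1$. We regard an ideal $J=(f_1,\dots,f_r)$ as the datum formed by the $z(z-f_i)$. The condition then becomes $v(J)\ge1$.

We shall take \emph{limits} of discs. Given a family of admissible discs and an ultrafilter on the index set, form the ultraproduct $K$ of the fields. Define the map to $K[[\xi]]$ and the shifts coefficient by coefficient, and take the limit $w$ of the weights. The result is admissible, because an inequality $\alpha\cdot w<j$ holds for almost all members of the family if it holds in the limit.

\begin{prop}\label{prop-opt}
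Let $R$ be as in Section~\ref{sec-discs}, with $\dim R\le n$. If an admissible disc exists, then an optimal centre exists. Every admissible disc of minimal invariant restricts to an optimal centre with the same weights.
\end{prop}
\begin{proof}
By taking limits we can minimise first $\mu_n$ and then $\sum w_i^2$. Consider an admissible disc of minimal invariant. Apply Proposition~\ref{prop-hull}, and then apply Lemma~\ref{lem-transfer} to each $P\in\bP$ with $a=1$, $\tau=0$ and $M=\lambda_n^2$. Here $\varepsilon=36\delta/M$. We obtain an admissible centre with
$$
\mu_n(w')\le\mu_n(w)-(6^{-n}-144/\lambda_n)\,\delta .
$$
Hence $\delta=0$, and $v|_R$ is a centre by Lemma~\ref{lem-der}(1). Lemma~\ref{lem-cartier} with $M=1$ provides shifts in $R$.
\end{proof}

Let $v$ be an optimal centre, with parameters $x$, and translate the polynomials so that all shifts are zero. The weight vector $w$ minimises $\inv$ on the polytope defined by $0\le w_i\le 1$ and by $\alpha\cdot w\ge j$ for the monomials $x^\alpha$ of the $a_j$. This polytope is rational, so $w$ is rational. With $N$ as in Section~\ref{sec-prel}, put $R^\dagger=\kappa[[s,x^\dagger]]$. The \emph{transform} $\bP^\dagger$ is the datum over $R^\dagger$ with coefficients $a_j/s^{Nj}$. Let $v^\dagger$ be the admissible centre which gives $x_i^\dagger$ the weight $w_i$ and $s$ the weight $0$.

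\begin{prop}[Rigidity]\label{prop-rigid}
Assume $\dim R<n$. Then $v^\dagger$ is the only optimal centre for $\bP^\dagger$, both on $R^\dagger$ and on $R^\dagger/(s)$. Moreover, $v$ is the only optimal centre for $\bP$.
\end{prop}
\begin{proof}
Let $v'$ be an optimal centre on $R^\dagger$ or on $R^\dagger/(s)$. The group $k^\times$ acts through the grading and preserves admissibility. Translate the disc of $v'$ by a transcendental scalar. By Proposition~\ref{prop-opt}, the result restricts to a centre with the same weights. That centre is dominated by every $k^\times$-translate of $v'$, hence equals each of them. So $v'$ is invariant.

We can therefore choose homogeneous parameters for $v'$, and homogeneous shifts of degree $N$. A parameter of degree $-1$ is a unit times $s$. The other parameters, multiplied by the $s^{Nw_i}$, are parameters for $v$ in $R$. The shifts, multiplied by $s^N$, are shifts for $v$. (In the case of $R^\dagger/(s)$, first lift them to $\kappa[[x^\dagger]]$.) After renaming, $v'$ has zero shifts and gives weights $w'_i$ to the $x_i^\dagger$.

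A monomial $x^\alpha$ of $a_j$ with $\alpha\cdot w=j$ occurs in the transform without a factor $s$, so $\alpha\cdot w'\ge j$. All other monomials have $\alpha\cdot w\ge j+1/N$. Hence $(1-\eta)w+\eta w'$ is admissible for $\bP$ when $\eta>0$ is small. Since $\inv(w')\le\inv(w)$, convexity of $\mu_n$ and strict convexity of $\sum w_i^2$ force $w'=w$. Then $s$, if present, must have weight $0$. Thus $v'=v^\dagger$.

Finally, any optimal centre on $R$ gives an admissible disc over $R^\dagger$ with the same non-zero weights, by expansion at the generic point of the $s$-axis. This disc restricts to $v^\dagger$ on $R^\dagger$, and so to $v$ on $R$.
\end{proof}

Now let $\bP$ be a datum on a smooth affine scheme $V$. Call a point $x$ \emph{small} if it has codimension less than $n$. For such a point, let $v_x$ be the optimal centre on $\widehat\OO_x$ and $\inv(x)$ its invariant. Put $\inv(x)=\infty$ if there is no admissible centre.

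Discs over $\OO_V$ are defined as before. A disc is \emph{located} at the image of the closed point of $\Spec S$. If that point specialises to $x$, the disc extends to $\widehat\OO_x$ after enlarging $K$: choose any prime of $\widehat\OO_x$ over the point and expand there. So Proposition~\ref{prop-opt} applies to such discs.

\begin{prop}\label{prop-centre}
The invariant has the following properties.
\begin{enumerate}
\item For data of bounded degree, there is no infinite strictly increasing sequence of values.
\item For each finite $c$, the set $\{\inv\le c\}$ is closed in the space of small points.
\item At small points, $\inv$ and $v_x$ are compatible with smooth morphisms.
\item Assume that the minimum of $\inv$ is finite, and let $Z$ be the closure of the locus where it is attained. Let $F$ be the filtration of $\OO_V$ by the valuations $v_\zeta$, for $\zeta$ the generic points of $Z$. Near each small point $x\in Z$, it is an admissible centre with support $Z$, and it induces $v_x$.
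\item Let $y\in B^+$ be a small point of the blow-up of $F$, lying over a small point $x$. Then $\inv(y)$, computed for $\bP^\dagger$, is strictly larger than the minimum in \textup{(4)}.
\end{enumerate}
\end{prop}
We call $F$ the \emph{optimal centre} of $\bP$ on $V$.
\begin{proof}
(1) Let $e$ bound the degrees. To an optimal centre attach the ideal $I\subset k[x_1,\dots,x_n]$ generated by the $x^{e!\alpha/j}$, for $x^\alpha$ a monomial of some $a_j$. The invariant is the minimum of $\inv$ over the $w\in[0,1]^n$ which give $I$ weight at least $e!$. By \cite{Ma}, every infinite sequence of monomial ideals contains $I_i\supset I_l$ with $i<l$. The $i$-th invariant is then at least the $l$-th.

(2) The set is stable under specialisation, by Proposition~\ref{prop-opt}. Let $\zeta$ be a generic point of its closure. Take the limit of the $v_x$ along an ultrafilter on the set which contains the traces of all non-empty open subsets of $\overline{\{\zeta\}}$. This is an admissible disc located at $\zeta$. By (1), the values of $\mu_n$ do not accumulate from below, so its invariant is at most $c$. Hence $\inv(\zeta)\le c$. In particular, $\inv$ attains a minimum.

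(3) \'Etale morphisms do not change the discs, so consider $V\times\Aff^r\to V$ and a small point $x'$ over $x$. Clearly $\inv(x')\le\inv(x)$. By (2) and invariance under translations, the generic point $x''$ of the fibre has $\inv(x'')\le\inv(x')$. In the disc of $v_{x''}$, the coordinates of $\Aff^r$ may be taken among the variables of weight zero. Setting them constant gives an admissible disc located at $x$. So the three invariants agree, and uniqueness gives the statement about centres.

(4) All parameters of $v_\zeta$ have positive weight. Otherwise, expansion at the generic point of its support would give an admissible disc with the same weights, located at a proper generisation of $\zeta$. So parameters and shifts for $v_\zeta$ can be chosen in $\OO_\zeta$.

Let $\zeta$ specialise to $x$. Each minimal prime $\mathfrak q$ of $\widehat\OO_x$ over $\zeta$ gives an extension of the disc of $v_\zeta$, and this extension restricts to $v_x$. So $\mathfrak q$ is the support of $v_x$. In particular $\mathfrak q$ and $\zeta$ are unique. The ideals $F_a\widehat\OO_x$ and $\{v_x\ge a\}$ are $\mathfrak q$-primary and agree at $\mathfrak q$, so they are equal. Parameters for $v_x$ can therefore be chosen in $\OO_x$. A shift $f/f'$ at $\zeta$ agrees with the shift at $x$ up to value $1$. So $f\in(f')+F_1$ holds in $\widehat\OO_x$, hence in $\OO_x$, and there is a shift in $\OO_x$.

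(5) If $s(y)\ne0$, use (3). Otherwise, translate the disc of $v_y$ by a transcendental element of $\Gm$. The new disc is located at a homogeneous prime in $B^+$. This prime specialises in $B$ to the point $s=x^\dagger=0$ over $x$, whose complete local ring is $R^\dagger$. If $\inv(y)\le\inv(x)$, the disc restricts to $v^\dagger$ by Propositions~\ref{prop-opt} and~\ref{prop-rigid}. Then all $x_i^\dagger$ with $w_i>0$ vanish at its location, which is impossible on $B^+$.
\end{proof}

\section{Principalisation and resolution of tame stacks}\label{sec-res}
Let $J$ be an ideal on a smooth stack $T$ covered by charts. Apply Proposition~\ref{prop-centre}(3) to the projections from $V\times_TV'$, for charts $V$ and $V'$. It shows that $\inv$ descends to a function on $|T|$ and that the filtrations $F$ glue along its minimal locus. The locus in $V$ where $F$ is a centre is open and invariant, and it contains all small points. So it is all of $V$.

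We may compute $\inv$ at generic points of the fibres of charts. Such points on $B^+$ lie over such points on $V$, so Proposition~\ref{prop-centre}(5) applies to them. The same remarks apply to the other two invariants used below. In each case, Proposition~\ref{prop-centre}(3) makes the resulting algorithm functorial for smooth morphisms.

\begin{algorithm}[Principalisation]\label{alg-princ}
The input is a smooth stack $T$ and an ideal $J$ with nowhere dense zero locus. The output is a sequence of weighted blow-ups over this locus, after which $J$ is invertible and supported on the simple normal crossings exceptional divisor.
\begin{itemize}
\item[\bf A1.] [Finished?] If $J$ is the unit ideal, stop.
\item[\bf A2.] [Blow up.] Blow up the optimal centre of $J$, replace $J$ by $s^{-N}J$, and return to A1.
\end{itemize}
\end{algorithm}
\begin{proof}[Proof of correctness of Algorithm~\ref{alg-princ}]
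The algorithm stops by Proposition~\ref{prop-centre}(1) and (5). Lemma~\ref{lem-snc} gives the normal crossings.
\end{proof}

For resolution we describe the multiplicity by finite projections, following Villamayor \cite{V}. We use Rees's theorem \cite{R}: in a complete local domain, two $\mm$-primary ideals $I\subset I'$ have the same multiplicity only if they have the same integral closure.

Let $V$ be normal, with maximal multiplicity $e>1$. \'Etale locally at a closed point of multiplicity $e$, a minimal reduction of the maximal ideal defines a finite surjection $V\to V_0$ of degree $e$ onto a smooth scheme. Let $\bP$ consist of the characteristic polynomials of algebra generators of $\OO_V$ over $\OO_{V_0}$.

Let $y\in V$ lie over $x\in V_0$. By the projection formula for multiplicities and Rees's theorem, $y$ has multiplicity at most $e$. Equality holds precisely when $y$ is the only point over $x$, the residue fields agree, and $\mm_y$ is integral over $\mm_x\OO_y$. For small $x$, this means that $\inv(x)$ is finite.

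In that case put $R=\widehat\OO_x$ and $O=\widehat\OO_y$. For a centre $F$ on $R$, let $\overline F_a\subset O$ be the ideal of elements whose characteristic polynomial has $j$-th coefficient in $F_{ja}$ for all $j$. These are the elements of value at least $a$ for every extension of the valuation. A centre with weights at most $1$ is admissible if and only if $O=R+\overline F_1$.

\begin{lemma}\label{lem-indep}
The value $\inv(x)$, and the filtration $\overline F$ given by the optimal centre, do not depend on the projection.
\end{lemma}
\begin{proof}
Let $R^*\subset O$ come from a second projection. Let $F$ be optimal on $R$, with parameters $x_i$ and weights $w_i$. The cotangent space of $O/\overline F_1=R/F_1$ has as basis the $x_i$ with $w_i<1$.

We claim that $R^*\to R/F_1$ is surjective. If not, a non-zero linear form $(c_i)$ on this space kills the image of $\mm_{R^*}$. Put $c_i=0$ when $w_i=1$, and lift the arc $x_i=c_i\tau$ to $O$. Let $\nu$ be the order along the lift, with $\nu(\tau)=1$. Then $\nu(F_j)>j$ for $j\ge1$. Hence $\nu(\overline F_1)>1$ and $\nu(\mm_{R^*})>1$. But $\nu(\mm_O)\le1$, although $\mm_O$ is integral over $\mm_{R^*}O$. This proves the claim.

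So $R^*$ has a regular system of parameters with $x_i^*\equiv x_i$ modulo $\overline F_1$. Let $F^*$ be the centre with these parameters and the weights $w_i$. Then $F_a^*\subset\overline F_a$. If all $w_i$ are positive and $l$ is sufficiently divisible, the ideals $(x_i^{l/w_i})O$ and $((x_i^*)^{l/w_i})O$ both have multiplicity $e\prod(l/w_i)$. Rees's theorem then gives $\overline{F^*}=\overline F$. In general, replace the zero weights by a small rational $\eta>0$ and intersect over $\eta$. Hence $O=R^*+\overline{F^*}_1$, so $F^*$ is admissible. The lemma follows by symmetry and uniqueness.
\end{proof}

On a normal stack $T$ covered by charts, we thus get an invariant on the locus of maximal multiplicity, and a filtration $\overline F$ supported where this invariant is minimal. We blow up $\overline F$ by the formula of Section~\ref{sec-prel}.

\begin{algorithm}[Resolution]\label{alg-res}
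The input is a normal stack $T$ covered by charts. The output is a proper birational morphism from a smooth stack, which is an isomorphism over the smooth locus.
\begin{itemize}
\item[\bf B1.] [Finished?] If the maximal multiplicity $e$ is $1$, stop.
\item[\bf B2.] [Blow up.] Blow up $\overline F$ and return to B1.
\end{itemize}
\end{algorithm}
\begin{proof}[Proof of correctness of Algorithm~\ref{alg-res}]
Locally, the scheme $B$ for $\overline F$ is the normalisation, in $k(V)(s)$, of the smooth scheme $B$ for $F$ on $V_0$. So it is normal, and it is finite of degree $e$ over a smooth scheme. In particular the multiplicity does not increase. Its coordinate ring contains $(f-h)/s^N$ for each generator $f$ with shift $h$, so the new datum may be chosen to contain $\bP^\dagger$. By Proposition~\ref{prop-centre}(1) and (5), the maximal multiplicity drops after finitely many steps. A normal variety of multiplicity one everywhere is smooth.
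\end{proof}

\section{The destackification algorithm}\label{sec-destack}
\subsection{Separating the wild part}
Let $X$ be as in Theorem~\ref{thm-main}, and assume for now that its generic stabilisers are trivial. \'Etale locally on $X_\cs$, we have $X=[W/G]$ with $W$ affine and $G$ finite. For a subgroup $G'\ne1$, let $I_{G'}$ be the ideal of its fixed scheme. The product of all $I_{G'}$ is determined at each point by the action of the stabiliser, so it defines an ideal on $X$. Let $X_1\to X$ be its normalised blow-up. The next lemma is a wild variant of the abelianisation in \cite{RY,BR}.

\begin{lemma}
Every stabiliser of $X_1$ has a normal Sylow $p$-subgroup with abelian quotient.
\end{lemma}
\begin{proof}
Let $G_o$ be the stabiliser of a closed point $o$ of the normalised blow-up of $W$. Let $G'$ be generated by the elements of $[G_o,G_o]$ of order prime to $p$, and suppose that $G'\ne1$. The ideal $I=I_{G'}\OO_o$ is invertible and $G_o$-stable, so $G'$ acts trivially on the line $I/\mm I$. For $f\in\OO_W$, the map $\gamma\mapsto\gamma f-f$ is therefore a homomorphism $G'\to I/\mm I$. It is zero, by the choice of $G'$. But the elements $\gamma f-f$ generate $I$, a contradiction. So $[G_o,G_o]$ is a $p$-group.
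\end{proof}

The Sylow $p$-subgroups thus form an open and closed subgroup of the inertia of $X_1$. Such a subgroup defines a coarsening $X_1\to T_1$ of Deligne--Mumford stacks, with that subgroup as relative inertia \cite[Appendix]{ATW20}. \'Etale locally on the coarse space it is
$$
[W/(C\rtimes H)]\to[V_1/H],\qquad V_1=W/C .
$$
Here $H$ is abelian of order prime to $p$, and $C=\langle\sigma\rangle$ has order $p$. (If the Sylow subgroup is trivial, replace $W$ by $W\times\ZZ/p$.) From now on we use only charts $V$ obtained from these charts $V_1$ by our blow-ups and root stacks. Let $W_V$ be the normalisation of $V$ in the generic $C$-torsor induced by $W\to V_1$.

On $V_1$, consider the ideal
$$
\mathfrak p=\{\sigma z-z:\ z\in\OO_W,\ (\sigma-1)^2z=0\}.
$$
It does not depend on the generator $\sigma$, it commutes with flat base change, and it is the unit ideal where $C$ acts freely. So it defines an ideal on $T_1$.

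Let $T$ be a smooth modification of $T_1$ with an effective divisor $D$. A \emph{presentation} of $D$ on a chart $V$ is a pair of homogeneous elements $t\in\OO_V$ and $z\in\OO_{W_V}$, such that $t$ is an equation for $D$ and $\sigma z=z+t$. We require $t$ and $z$ to have even degree for each factor $\Gm$ of the group of the chart. Then $f=z^p-t^{p-1}z$ lies in $\OO_V$, and the generic torsor is $u^p-u=f/t^p$.

If $\mathfrak p\OO_T=\OO(-D)$, then $T$ is covered by charts with presentations. Indeed, $\ker(\sigma-1)^2\subset\OO_W$ is spanned by $H$-eigenvectors, and $\sigma-1$ takes these to $H$-eigenvectors.

\subsection{Cleaning}
Given a presentation, regard $z$ as a coordinate on $A=V\times\Aff^1$, and consider the ideal
$$
(g,t^p)\subset\OO_A,\qquad g=z^p-t^{p-1}z-f .
$$
Its zero locus is finite over $V$ and maps homeomorphically onto $\{t=0\}$. Points of codimension at most $d$ in $V$ correspond to small points of $A$. \'Etale locally, two presentations differ by $z\mapsto az+h$ with $a$ a unit and $h\in\OO_V$, and this substitution identifies the two ideals. So their invariants define a function on $|D|$. As in Section~\ref{sec-res}, the optimal centre is a centre on all of $A$.

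\begin{lemma}\label{lem-align}
Assume that the optimal centre $F$ of $(g,t^p)$ has all weights less than $1$. Then $F^V=F\cap\OO_V$ is a centre on $V$. Moreover, there is $h\in\OO_V$, unique modulo $F^V_{1/p}$, such that $F$ is obtained from $F^V$ by adding the parameter $z-h$ with weight $1/p$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq-trans}
\partial_z^{(j)}F_a\subset F_{a-j/p}.
\end{equation}
This can be checked at a generic point $\zeta$ of the support, and there on the parameters $x_i$ of $v=v_\zeta$. If it fails, then
$$
\rho=\max_{i,\ j\ge1}\ \bigl(w_i-v(\partial_z^{(j)}x_i)\bigr)/j
$$
is greater than $1/p$. Let $c$ be a variable of degree $\rho$. The substitution $z\mapsto z+c$ induces a graded $\kappa(\zeta)[c]$-automorphism $\psi$ of $(\gr_v\OO_\zeta)[c]=\kappa(\zeta)[x,c]$. It adds to each $x_i$ a multiple of $c$, and at least one of these multiples is non-zero. We have
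$$
g(z+c)=g+c^p-t^{p-1}c,
$$
and the last two terms have weight greater than $1$, since $v(t)\ge1/p$. So $\psi$ fixes the classes of $g$ and $t^p$ in degree one.

Now regard $c$ as a transcendental scalar. Composing $\psi$ with the standard disc gives a disc over $\kappa(\zeta)[x]$ with weights $w$, admissible for these two classes. It is located at a homogeneous prime, so it extends to the completion $R^\dagger/(s)$. By Propositions~\ref{prop-opt} and~\ref{prop-rigid}, it gives each $x_i$ the value $w_i$. But some $\psi(x_i)$ contains a term of smaller degree in $x$. This contradiction proves \eqref{eq-trans}.

Let $o$ be a closed point of the support, and let $x_i$ now be parameters for $F$ at $o$. On the line through $o$ in the $z$-direction, $g$ has order exactly $p$. By \eqref{eq-trans}, each $x_i$ has order at least $pw_i$ on this line. Since $g\in F_1$, some $x_i$ of positive weight has order exactly $j=pw_i$. As $w_i<1$, we have $0<j<p$. Hence $\partial_z^{(j-1)}x_i$ lies in $F_{1/p}$ and has order one on the line. By Weierstrass preparation, $z-h\in F_{1/p}\widehat\OO_{A,o}$ for some $h$ in the completion of $\OO_V$.

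Parameters of weight greater than $1/p$ have $\partial_zx_i(o)=0$. So $z-h$ can replace a parameter of weight exactly $1/p$. Each remaining parameter can be replaced by
$$
x_i|_{z=h}=\sum_j(h-z)^j\,\partial_z^{(j)}x_i,
$$
which has value at least $w_i$ by \eqref{eq-trans}. This proves the lemma after completion. The support of $F$ is finite and injective over $V$, so $F\cap\OO_V$ commutes with completion. Thus $F^V$ is a centre, and $\OO_V/F^V_{1/p}\to\OO_A/F_{1/p}$ is an isomorphism. We take $h$ to be a lift of the class of $z$.
\end{proof}

We say that a rational function $\phi$ on a chart of a standard pair $(T,E)$ is \emph{monomial} if locally there is a rational function $m$, with divisor supported on $E$, such that $m\phi$ is regular and $m\,d\phi$ is a nowhere vanishing section of $\Omega^1(\log E)$. The pair is \emph{prepared} if it is covered by charts on which the generic torsor is $u^p-u=\phi$, with $\phi$ homogeneous and either regular or monomial.

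\begin{algorithm}[Cleaning]\label{alg-clean}
The input is a pair $(T,E)$ produced by Algorithm~\ref{alg-princ}, and a divisor $D$ supported on $E$ which has presentations. The output is a sequence of weighted blow-ups over $D$, after which the pair is prepared.
\begin{itemize}
\item[\bf C1.] [Finished?] If $\mu_n\ge\lambda_n$ at every point of $D$, stop.
\item[\bf C2.] [Blow up.] Blow up the centre $F^V$ on the minimal locus of the invariant. Replace $D$ by its pull-back minus $N/p$ times the exceptional divisor, and return to C1.
\end{itemize}
\end{algorithm}
\begin{proof}[Proof of correctness of Algorithm~\ref{alg-clean}]
In Step C2 we have $\mu_n<\lambda_n$. So all weights are less than $1$, and Lemma~\ref{lem-align} applies. By uniqueness, $h$ can be chosen homogeneous of the same degree as $z$. Then $(z-h)/s^{N/p}$ and $t/s^{N/p}$ form a presentation of the new divisor. The new ambient space $B^+\times\Aff^1$ is open in the scheme $B^+$ for $F$, and the new ideal is $s^{-N}(g,t^p)$. By Proposition~\ref{prop-centre}(1) and (5), the algorithm stops. By Lemma~\ref{lem-snc}, the result is a standard pair.

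If $g$ had order at least two at a small point of $\{g=t=0\}$, the centre with all weights $1/2$ would be admissible, and it has $\mu_n<\lambda_n$. So at the end, $\{g=0\}$ is smooth at all such points. By homogeneity it is smooth everywhere along $t=0$. There $dg=-df$, so $df\ne0$. Since $f$ is invariant under the involutions of Lemma~\ref{lem-snc}, $df$ is also non-zero in $\Omega^1(\log E)$. Hence $\phi=f/t^p$ is monomial on an invariant neighbourhood of $\{t=0\}$, and it is regular where $t\ne0$.
\end{proof}

\subsection{Removing the tame stackiness}
\begin{lemma}\label{lem-prep}
Each step of the sequence in Theorem~\ref{thm-bergh} takes a homogeneous monomial function $\phi$ to a monomial function. For root stacks, and for ordinary or weighted blow-ups whose parameters are equations of components of $E$, the same function $m$ can be used afterwards.
\end{lemma}
\begin{proof}
In the cases of the second sentence, $\Omega^1(\log E)$ pulls back to a subbundle of the new sheaf of logarithmic forms, and there is nothing more to prove.

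Consider a centre $Z$ as in Theorem~\ref{thm-bergh}, given near $o$ by a subgroup scheme $\Delta$. Choose $\Delta$-homogeneous parameters which include equations $s_j$ for the components of $E$. The ideal of $Z$ is generated by some of the $s_j$ and by further parameters $y_i$ of non-zero degree. Take $m$ to be a Laurent monomial in the $s_j$, and put $f=m\phi$ and $\omega=m\,d\phi$.

At a point over $o$, the pull-back map on fibres of logarithmic forms has kernel $\langle dy_i\rangle$. So we are done unless $\omega(o)$ lies in this span. In that case $\omega$, and hence $f$, has non-zero degree. Thus $f$ vanishes on $Z$ and $\omega(o)=df(o)$, and we may assume $f=y_1$.

On the $y_1$-patch of the blow-up, $\phi=y_1/m$ has divisor supported on the new boundary. The form $d\log\phi$ vanishes nowhere there, because $d\log y_1$ and the $d\log s_j$ are part of a basis. On the other patches $y_1=sy_1'$, where $s$ defines the exceptional divisor. There
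$$
(m/s)\,d\phi=dy_1'-y_1'\,d\log(m/s),
$$
which also vanishes nowhere.
\end{proof}

The divisor of $m$ need not stay effective, so one more step is required. On a prepared pair, write $m=m_+/m_-$ locally, with $m_+$ and $m_-$ regular and coprime. Put $\mathfrak a=(m_+,m_-)$ where $\phi$ is monomial, and $\mathfrak a=(1)$ where $\phi$ is regular.

These ideals glue. To see this, let $\nu$ be a divisorial valuation which is monomial in the equations of $E$ at the given point. We claim that the least pole order at $\nu$ of a representative $\phi'=\phi+h^p-h$ is $\max(\nu(m),0)$. If $\nu(m)>0$ and $\phi'$ had a smaller pole, then so would $h$. Then $d\phi=d\phi'+dh$ would have logarithmic pole order less than $\nu(m)$, which is false. So the function $\nu\mapsto\max(\nu(m),0)$ depends only on the torsor, \'etale locally, and this function determines $\mathfrak a$.

\begin{algorithm}[Destackification]\label{alg-destack}
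The input is a pair $(X,\Sigma)$ as in Theorem~\ref{thm-main}. The output is the morphism $X'\to X$.
\begin{itemize}
\item[\bf D1.] [Separate the wild part.] Let $X\to X_\rig$ be the rigidification by the generic stabiliser \cite[\S2.4]{BR}. Form $X_1\to X_\rig$ and $X_1\to T_1$.
\item[\bf D2.] [Resolve.] Apply Algorithm~\ref{alg-res} to $T_1$.
\item[\bf D3.] [Principalise.] Apply Algorithm~\ref{alg-princ} to the product of $\mathfrak p$ and the reduced ideal of the complement of $U_\cs$. Define $D$ by $\mathfrak p\OO=\OO(-D)$.
\item[\bf D4.] [Clean.] Apply Algorithm~\ref{alg-clean}.
\item[\bf D5.] [Destackify.] Apply Theorem~\ref{thm-bergh}.
\item[\bf D6.] [Separate zeros and poles.] Apply Algorithm~\ref{alg-princ} to $\mathfrak a$, appending the exceptional divisors to $E$.
\item[\bf D7.] [Destackify again.] Apply Theorem~\ref{thm-bergh}, and then take the $p$-th root of every component of the divisor. Call the result $(T,E)$.
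\item[\bf D8.] [Restore the wild part.] Let $X'_\rig$ be the normalisation of the closure of $U_\cs$ in $X_1\times_{T_1}T$, and put $X'=X\times_{X_\rig}X'_\rig$.
\end{itemize}
\end{algorithm}
\begin{proof}[Proof of correctness of Algorithm~\ref{alg-destack}]
After Step D4 we have a prepared standard pair with diagonalisable stabilisers, whose divisor is the complement of $U_\cs$. By Lemma~\ref{lem-prep}, it is still prepared after Step D5. It is now a root stack over a standard pair, so it is \emph{toroidal}: on a chart, the stabiliser of a point acts trivially on the intersection of the components through that point.

Locally, $\mathfrak a$ is the pull-back of a monomial ideal under the smooth map to affine space given by the equations of $E$. The optimal centre of a monomial ideal is invariant under the torus. So all centres in Step D6 have equations of components as their parameters of positive weight. Such blow-ups, and root stacks along components, preserve toroidal standard pairs, as one sees in the coordinates $(s,x^\dagger)$. On a toroidal pair, fixed schemes are locally intersections of components. Hence all centres in Step D7 are locally intersections of components too.

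By Lemma~\ref{lem-prep}, the functions $m$ can therefore be kept unchanged through Steps D6 and D7. After Step D6, locally either $m^{-1}$ or $m$ is regular. In the first case $\phi$ is regular, and we put $t=1$. In the second case we may take $m=t^p$ after Step D7. In both cases $t$ and $f=t^p\phi$ satisfy the conditions of Definition~\ref{def-as}.

The hypersurface $z^p-t^{p-1}z=f$ is then smooth, so it equals $W_V$. Since $X'_\rig\times_TV=[W_V/C]$, the morphism $X'_\rig\to T$ is an Artin--Schreier stack. In particular $X'_\cs=T_\cs$. By Step D7, the stack $T$ is a root stack over the standard pair $(T_\cs,E_\cs)$. This proves properties (1)--(3) of Theorem~\ref{thm-main}.

The morphism $T\to T_1$ is proper, and its relative stabilisers are subgroups of tori. So the same holds for $X'\to X$. No step changes $U$. Finally, the construction depends only on $X_\rig$ and $\Sigma$. Fixed ideals, normalisations, the coarsening $T_1$ and the ideals $\mathfrak p$ and $\mathfrak a$ all commute with smooth base change on $X_\cs$, and so do the algorithms applied to them. This gives the functoriality and completes the proof of Theorem~\ref{thm-main}.
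\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-clean}]
Let $W$ be the normalisation of $Y_0$ in the torsor $\chi$. Apply Algorithm~\ref{alg-destack} to $[W/(\ZZ/p)]$, with $\Sigma$ the complement of $U$, and put $Y=T_\cs$. The groups $H$ are trivial, so the functions $\phi$ have degree zero. They are therefore rational functions \'etale locally on $Y$.

Where $\phi$ is regular, $\chi$ is unramified. Elsewhere, note that a chart $V\to Y$ is flat and pulls $\Omega^1_Y(\log E_\cs)$ back to a subbundle of $\Omega^1_V(\log E)$. The coefficients of $d\phi$ generate a fractional ideal on $Y$ which pulls back to $(t^{-p})$. So this ideal is $\OO(D')$ for an effective divisor $D'$, and it contains $\phi$. Thus $D'$ is the Swan divisor of $\chi$, and the refined Swan conductor $d\phi$ vanishes nowhere as a section of $\Omega^1_Y(\log E_\cs)(D')|_{D'}$. This is cleanliness in the sense of \cite{Ka}.
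\end{proof}

\end{document}
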